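\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\per}{\operatorname{per}}

\begin{document}

\title{Symplectically knotted tori in a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in a projective K3 surface, infinitely many connected symplectic tori which are smoothly isotopic but pairwise not isotopic through symplectic surfaces, and we show that their smooth isotopy class ceases to contain a symplectic surface after a deformation of the symplectic form which keeps their area fixed.
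\end{abstract}

\maketitle

\section{Introduction}

An embedded surface $V$ in a symplectic $4$-manifold $(M,\omega)$ is \emph{symplectic} if $\omega$ restricts to an area form on it. Two such surfaces are \emph{symplectically isotopic} if they are joined by a smooth family of embedded symplectic surfaces. In some cases the homology class is the only invariant, for instance in $\C P^2$ up to degree $17$, by Siebert--Tian \cite{sie-tia}. On the other hand, Fintushel--Stern \cite{fin-ste} found infinitely many non-isotopic symplectic tori in a single class, and many other examples followed \cite{etg-par,par-pod-vid,smi,vid}. These examples are distinguished by fundamental groups or by Seiberg--Witten invariants, so they are not even smoothly isotopic. To our knowledge, it has remained open whether smoothly isotopic symplectic surfaces in a closed symplectic $4$-manifold must be symplectically isotopic.

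For Lagrangian spheres, Seidel \cite{sei1} showed that the analogous statement is false. His tool is the squared Dehn twist, a symplectomorphism which is smoothly isotopic to the identity and which arises as the monodromy of a loop of K\"ahler structures \cite{sei2}. Such a twist does not knot a complex curve which deforms along the loop, because the curves of the family provide a symplectic isotopy. One therefore has to look at surfaces which are far from being complex.

A related question, raised by Dorfmeister--Li--Wu \cite{dor-li-wu}, is whether a symplectic surface persists when the symplectic form is deformed. For $b^+(M)=1$ they proved that it does: if $\tilde\omega$ is deformation equivalent to $\omega$ and has positive integral on a connected $\omega$-symplectic surface $V$, then $V$ is smoothly isotopic to an $\tilde\omega$-symplectic surface (see also \cite{dor-li}).

In this paper we answer both questions negatively, using one torus. We attach a winding number to certain loops of cohomologous symplectic forms on a K3 surface. It is an integer variant of an invariant of Smirnov \cite{smir}, which builds on the work of Kronheimer \cite{kro}. We show that it vanishes when the loop carries two disjoint symplectic tori meeting a given $(-2)$-class with opposite signs. The main difficulty is to obtain the same conclusion from a single connected surface. For this we braid a torus in such a way that a second pseudoholomorphic torus is forced to exist in its complement.

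\begin{theorem}\label{th1}
There exist a projective K3 surface $X$ with an integral K\"ahler form $\omega$, a connected symplectic torus $V\subset X$, and a symplectomorphism $\psi$ of $(X,\omega)$ smoothly isotopic to the identity, such that the tori $\psi^n(V)$, $n\in\Z$, are pairwise not symplectically isotopic.

Moreover, for each $n$, the tori $V$ and $\psi^n(V)$ are symplectically isotopic with respect to some symplectic forms arbitrarily close to $\omega$.
\end{theorem}

\begin{theorem}\label{th2}
For the same $X$, $\omega$ and $V$, there is a path of symplectic forms $\omega_s$, $s\ge0$, with $\omega_0=\omega$ and $\int_V\omega_s=\int_V\omega$, such that for large $s$ no $\omega_s$-symplectic surface is smoothly isotopic to $V$.
\end{theorem}

\begin{remark}
(i) The torus $V$ represents twice the fibre class of an elliptic fibration. The map $\psi$ is the monodromy of a loop going twice around a nodal degeneration, so it is a squared Dehn twist \cite{sei2}. We do not use this description.

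\noindent(ii) Theorem \ref{th2} shows that the relative symplectic cone of \cite{dor-li} can be non-empty and yet strictly smaller than the set of symplectic classes which are positive on the surface. It concerns the smooth isotopy class of $V$, not its homology class.

\noindent(iii) The proof of Theorem \ref{th1} uses a $(-2)$-class orthogonal to $[\omega]$. It does not decide what happens for a generic symplectic class, and it does not produce non-isotopic symplectic forms.
\end{remark}

Several ingredients come from earlier work. Stretching a neck around a surface to exclude monopoles is due to Kronheimer--Mrowka \cite{kro-mro}, and simultaneous stretching along disjoint surfaces was combined with wall crossing by Konno \cite{kon}. Braided tori and the invariants of fibre sums along them appear in \cite{fin-ste,mcm-tau}. The relation between holomorphic tori and periodic orbits of surface maps is that of Ionel--Parker \cite{ion-par1}.

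\section{Preliminaries}

Let $X$ be the oriented smooth manifold underlying a K3 surface. We identify $H_2(X)$ with $H^2(X)$. The intersection form has signature $(3,19)$, so the cone
\[
\cP=\{x\in H^2(X,\R): x^2>0\}
\]
is homotopy equivalent to $S^2$. A \emph{root} is an integral class of square $-2$. A metric $g$ splits each class as $x=x^++x^-$, according to the self-dual and anti-self-dual parts of its harmonic representative. The squared $L^2$ norm of this representative is $\|x\|^2=(x^+)^2-(x^-)^2$.

Every symplectic form on $X$ has $c_1=0$ \cite{tau1}. In particular, symplectic tori have square zero. Let $(\omega,J)$ be an almost-K\"ahler structure, with metric $g=\omega(\cdot,J\cdot)$. Its hermitian Ricci form $\rho$ is then exact, and we put
\[
\mu=\tfrac12\rho^+ .
\]
The form $\mu$ vanishes wherever the structure is K\"ahler and Ricci-flat, and it changes sign when $(\omega,J)$ is replaced by $(-\omega,-J)$.

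Fix a root $\delta$ and a hermitian line bundle $L$ with $c_1(L)=\delta$. Let $\Pi$ be the contractible space of pairs $(g,\eta)$, where $g$ is a metric and $\eta$ is a real $g$-self-dual $2$-form. The Seiberg--Witten equations for a unitary connection $A$ on $L$ and a positive $L$-valued spinor $\Phi$ are
\begin{equation}\label{sw}
D_A\Phi=0,\qquad iF_A^++q(\Phi)=\eta .
\end{equation}
Here $q(\Phi)$ is the real self-dual form such that $\langle F\cdot\Phi,\Phi\rangle=-\langle iF,q(\Phi)\rangle$ for all imaginary self-dual forms $F$. Its norm is a fixed positive multiple of $|\Phi|^2$. By the Lichnerowicz formula, every solution satisfies
\begin{equation}\label{energy}
\|F_A^+\|^2\le\int_X\langle iF_A^+,\eta\rangle-\frac14\int_X s_g|\Phi|^2,
\end{equation}
where $s_g$ is the scalar curvature. Since $[iF_A]=2\pi\delta$, we also have
\begin{equation}\label{lower}
\|F_A^+\|^2\ge4\pi^2(\delta^+)^2 .
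\end{equation}

We call $(g,\eta)$ \emph{empty} if \eqref{sw} has no solution, reducible or not. This is an open condition. Let $\eta_h$ be the harmonic part of $\eta$, and define
\[
\per(g,\eta)=[\eta_h]-2\pi\delta^+ .
\]
A reducible solution exists exactly when this self-dual class is zero. Hence $\per$ sends empty pairs to $\cP$. Note that $\mu_h=0$, since $\rho$ is exact.

We need two known results. The first is Taubes' vanishing theorem \cite{tau2}, whose constants are uniform in compact families (see also \cite{kro}).

\begin{theorem}[Taubes]\label{taubes}
Let $(\omega,J)$ vary in a compact family of almost-K\"ahler structures on $X$ with $\delta\cdot[\omega]\le0$. There is $r_0>0$ such that $(g,\mu+r\omega)$ is empty for all $r\ge r_0$.
\end{theorem}

The second is a special case of the wall crossing formula for families \cite{li-liu} (see also \cite{bar-kon}).

\begin{theorem}[Li--Liu]\label{wall}
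Let $B$ be a closed connected oriented surface and $c:B\to\Pi$ a continuous family of empty pairs. Then $\per\circ c:B\to\cP$ has degree zero.
\end{theorem}

Indeed, $b_1(X)=0$, $b^+(X)=\dim B+1$, the expected dimension for \eqref{sw} is $-2$, and $D_A$ has index $1$. In this situation the formula says that the integer-valued Seiberg--Witten invariants of two families over $B$ differ, up to sign, by the difference of the degrees of their period maps. The invariant vanishes both for $c$ and for a generic constant family.

\section{Loops of symplectic forms}

Fix a class $a\in\cP$ with $a\cdot\delta=0$, and let $\cS_a$ be the space of symplectic forms in the class $a$. The two sets $\cP_\pm=\{x\in\cP:\pm x\cdot a>0\}$ are contractible, since we can scale to zero the component of $x$ orthogonal to $a$.

\begin{definition}
A \emph{bridge} over a loop $\omega_t$, $t\in S^1$, in $\cS_a$ is a continuous family of empty pairs $c:S^1\times\R\to\Pi$ such that, for some loop of $\omega_t$-compatible almost-complex structures $J_t$,
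\[
c(t,s)=(g_t,\ \pm\mu_t+s\omega_t)\qquad\text{for }\pm s\gg0 .
\]
\end{definition}

For $\pm s\gg0$ we have $\per c(t,s)=sa-2\pi\delta^+\in\cP_\pm$. Capping off the two ends of $\per\circ c$ inside $\cP_\pm$ gives a map $S^2\to\cP$, well defined up to homotopy. Its degree is called the \emph{degree} of the bridge.

\begin{lemma}\label{inv}
Bridges over freely homotopic loops in $\cS_a$ have the same degree.
\end{lemma}
\begin{proof}
Choose compatible almost-complex structures along the homotopy, extending the two given loops. Truncate both bridges at $s=\pm r$, with $r$ large, and join their ends by the pairs $(g,\pm(\mu+r\omega))$ along the homotopy. These pairs are empty by Theorem \ref{taubes}, applied to $(\omega,J)$ and to $(-\omega,-J)$, and their periods lie in $\cP_\pm$. We obtain a torus of empty pairs whose degree is the difference of the two degrees. We conclude by Theorem \ref{wall}.
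\end{proof}

When a loop is freely homotopic to one which admits a bridge, we call the degree of that bridge the \emph{winding number} of the loop. Composing the loop with a map $S^1\to S^1$ of degree $m$ multiplies the winding number by $m$.

\subsection{A loop of K\"ahler forms}

Let $\mathcal K$ be the set of pairs $(\kappa,[\Omega])$, with $\kappa\in\cP$ and $[\Omega]\in\mathbb P(H^2(X,\C))$, such that
\[
\Omega^2=0,\qquad \Omega\cdot\bar\Omega>0,\qquad \kappa\cdot\Omega=0,
\]
and such that no root is orthogonal to both $\kappa$ and $\Omega$. By the Torelli theorem and the surjectivity of the period map \cite[VIII.12 and VIII.14]{bhpv}, $\mathcal K$ carries a smooth family of marked K3 surfaces. The fibre over $(\kappa,[\Omega])$ is the unique marked K3 surface with period $[\Omega]$ on which $\kappa$ is a K\"ahler class. By Yau's theorem \cite{yau} and the implicit function theorem, the fibres carry Ricci-flat K\"ahler forms in the classes $\kappa$, depending smoothly on the parameters.

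\begin{proposition}\label{kahler}
Suppose that $a$ is a K\"ahler class for a complex structure $I$ on $X$. The component of $\cS_a$ containing the $I$-K\"ahler forms contains a loop $\omega_t$ with winding number $\pm1$. If $\beta$ is a closed form in the class $\delta$ and $\varepsilon>0$ is small, then the loop $\omega_t+\varepsilon\beta$ is contractible in $\cS_{a+\varepsilon\delta}$.
\end{proposition}
\begin{proof}
Let $D$ be the connected component of the space of periods orthogonal to $a$ which contains the period of $I$. A root orthogonal to the self-dual subspace has norm $\sqrt2$. Hence the roots orthogonal to $a$ cut out a locally finite family of complex hypersurfaces in $D$, and their complement $D^\circ$ is connected.

The hypersurface $\delta^\perp$ is non-empty, because the orthogonal complement of $a$ and $\delta$ has signature $(2,18)$. Choose a point of it lying on no other of these hypersurfaces, and a small closed holomorphic disc $[\Omega_z]$, $z\in\Delta$, transverse to $\delta^\perp$ at that point $z=0$. Let $\delta_z$ be the orthogonal projection of $\delta$ to the plane spanned by $\operatorname{Re}\Omega_z$ and $\operatorname{Im}\Omega_z$. If $\Delta$ and $\varepsilon_0$ are small, then
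\[
(z,\varepsilon)\longmapsto\big(a+\varepsilon(\delta-\delta_z),\,[\Omega_z]\big)
\]
maps $Y=(\Delta\times[0,\varepsilon_0])\setminus\{(0,0)\}$ to $\mathcal K$. Indeed, only the roots $\pm\delta$ have to be tested. They are orthogonal to $\Omega_z$ only for $z=0$, and then $\delta\cdot(a+\varepsilon\delta)=-2\varepsilon\neq0$.

Join the period of $I$ to a point of $\partial\Delta$ by a path in $D^\circ$, keeping the K\"ahler class $a$. The space obtained by attaching this path to $Y$ is contractible, so the family over it is smoothly trivial. We thus obtain Ricci-flat K\"ahler forms $\kappa_{z,\varepsilon}$ on the fixed manifold $X$. Let $\omega_t$ be the loop $\kappa_{z,0}$, $z\in\partial\Delta$. It lies in the required component of $\cS_a$.

Along this loop $\delta^+=\delta_z\ne0$. Put $c(t,s)=(g_t,s\omega_t)$. For a solution of \eqref{sw}, the inequality \eqref{energy} reads $\|F_A^+\|^2\le2\pi s\,\delta\cdot a=0$, which contradicts \eqref{lower}. Since $\mu_t=0$, the family $c$ is a bridge. Its period map $sa-2\pi\delta_z$ is the suspension of the loop $-2\pi\delta_z$ in $\cP\cap a^\perp\simeq S^1$. This loop has degree $\pm1$, because $\Omega_z\cdot\delta$ has a single simple zero in $\Delta$.

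Finally, for $\varepsilon>0$, add to $\kappa_{z,\varepsilon}$ the real part of the holomorphic $2$-form representing $\varepsilon\delta_z$. As $z$ ranges over $\Delta$, this gives a disc in $\cS_{a+\varepsilon\delta}$. Its boundary tends to $\omega_t$ as $\varepsilon\to0$, so for small $\varepsilon$ it is linearly homotopic to $\omega_t+\varepsilon\beta$.
\end{proof}

\subsection{Loops carrying two disjoint tori}

\begin{proposition}\label{two}
Let $\omega_t$ be a smooth loop in $\cS_a$. Suppose that there are smooth loops of disjoint embedded $\omega_t$-symplectic tori $V_t$ and $R_t$, whose classes $V$ and $R$ satisfy
\[
\delta\cdot V<0<\delta\cdot R .
\]
Then $\omega_t$ has winding number zero.
\end{proposition}
\begin{proof}
We first choose suitable metrics. On $V_t$ take a flat metric $g_V$ with area form $\omega_V=\omega_t|_{V_t}$. On its symplectic normal bundle, which is trivial, take a compatible hermitian structure and a flat unitary connection. The spaces of such choices are connected (for the metric, by Moser's lemma), so the choices can be made smoothly in $t\in S^1$. By the symplectic neighbourhood theorem with parameters \cite{mcd-sal}, on a punctured neighbourhood of $V_t$ we have
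\[
\omega_t=\omega_V+d\varrho\wedge\vartheta ,
\]
where $\varrho$ is half the squared radius and $\vartheta$ is the connection form, which is closed. Do the same for $R_t$. Choose a loop of compatible metrics $g_t$ equal to $g_V+d\varrho^2+\vartheta^2$ on a collar $\{\epsilon\le\varrho\le2\epsilon\}$ around $V_t$, and of the same form on a disjoint collar around $R_t$. From now on we omit $t$ from the notation. All constants are uniform in $t$.

Let $\chi(\varrho)\ge0$ be supported in $(\epsilon,2\epsilon)$, with $2\pi\int\chi=1$. For $u,v\ge0$, define $(g_{u,v},\omega_{u,v})$ by replacing $d\varrho$ with $(1+u\chi)\,d\varrho$ on the first collar and with $(1+v\chi)\,d\varrho$ on the second. This is an almost-K\"ahler structure, with
\[
[\omega_{u,v}]=a+uV+vR .
\]
It is flat and K\"ahler on the collars, and independent of $(u,v)$ on their complement $Z$. In particular, $\mu$ and the scalar curvature are supported in $Z$ and do not depend on $(u,v)$.

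Suppose that $u+v=\ell>0$, and put $b=uV-vR$. Then $b^2=0$ and $\delta\cdot b\le-\ell$. The class $b$ is represented by the form equal to $u\chi\,d\varrho\wedge\vartheta$ on the first collar and to $-v\chi\,d\varrho\wedge\vartheta$ on the second. Its squared $L^2$ norm for $g_{u,v}$ is at most $u\,a\cdot V+v\,a\cdot R$. Since $\ell\le\|\delta\|\,\|b\|$ and $\|\delta\|^2=2(\delta^+)^2+2$, there is a constant $C_0$, independent of $u,v$, such that
\begin{equation}\label{neck}
(b^+)^2\le C_0\ell,\qquad(\delta^+)^2\ge\frac{\ell}{2C_0}-1 .
\end{equation}

Consider the concatenation of the following five paths in $\Pi$:
\begin{enumerate}
\item $(g_{u,0},\ \mu+r_0\omega_{u,0})$, where $u$ goes from $0$ to $\ell$;
\item $(g_{\ell,0},\ \lambda(\mu+r_0\omega_{\ell,0}))$, where $\lambda$ goes from $1$ to $0$;
\item $(g_{u,v},\ 0)$, where $u+v=\ell$ and $v$ goes from $0$ to $\ell$;
\item $(g_{0,\ell},\ -\lambda(\mu+r_0\omega_{0,\ell}))$, where $\lambda$ goes from $0$ to $1$;
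\item $(g_{0,v},\ -\mu-r_0\omega_{0,v})$, where $v$ goes from $\ell$ to $0$.
\end{enumerate}
On (2), (3) and (4) we have $u+v=\ell$ and $\eta=\lambda'\mu+r\omega_{u,v}$, with $|\lambda'|\le1$ and $r\,\delta\cdot[\omega_{u,v}]\le-|r|\ell$. For a solution, the second equation in \eqref{sw} gives $|\Phi|^2\le C(|F_A^+|+1+|r|)$. Hence \eqref{energy} yields
\[
\|F_A^+\|^2\le-2\pi|r|\ell+C_1\big(\|F_A^+\|+1+|r|\big),
\]
where $C_1$ is independent of $\ell$ and $r$. If $2\pi\ell\ge C_1$, this bounds $\|F_A^+\|$ independently of $\ell$ and $r$. For large $\ell$, the bound contradicts \eqref{lower} and \eqref{neck}. Fix such an $\ell$, also large enough that $\ell/(2C_0)-1>C_0/\ell$. Then (2), (3) and (4) are empty, whatever the value of $r_0>0$.

Next choose $r_0$ by Theorem \ref{taubes}, for the compact families of forms $\omega_{u,0}$ and $-\omega_{0,v}$, where $0\le u,v\le\ell$. These forms are non-positive on $\delta$, so (1) and (5) are empty. Adding the two rays $(g_{0,0},\pm(\mu+r\omega_{0,0}))$, $r\ge r_0$, we obtain a bridge.

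To compute its degree, define a path of classes $b$, independent of $t$, as follows. It equals $a$ on the positive ray, moves linearly to $\ell V$ along (1), and stays there along (2). It equals $uV-vR$ along (3), stays at $-\ell R$ along (4), moves linearly to $-a$ along (5), and stays there on the negative ray. Always $b\ne0$ and $b^2\ge0$, so $b^+\ne0$ for every metric.

We claim that $\per$ is never a negative multiple of $b^+$. On the positive ray and along (1) and (2), both classes pair positively with the self-dual class $[\omega_{u,0}]$. Along (4) and (5) and on the negative ray, both pair negatively with $[\omega_{0,v}]$. Along (3) we have $\per=-2\pi\delta^+$. If $\delta^+=\nu b^+$ with $\nu>0$, then $\delta-\nu b$ is anti-self-dual, so
\[
0\ge(\delta-\nu b)^2\ge-2+2\nu\ell .
\]
Thus $\nu\le1/\ell$ and $(\delta^+)^2\le C_0/\ell$. This contradicts \eqref{neck} and proves the claim.

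It follows that $\per$ is linearly homotopic in $\cP$ to $b^+$. Now deform all the metrics linearly to one fixed metric. During both homotopies the ends stay in $\cP_\pm$, since $a^+\cdot a>0$ for every metric. The resulting map is independent of $t$, so the degree is zero.
\end{proof}

\section{A braided torus}

Let $(X,I)$ be the elliptic K3 surface $\pi:X\to\C P^1$ with Weierstrass equation
\[
w_2^2=w_1^3+f(z),
\]
where $f$ has degree $12$ and simple zeros, six inside and six outside the unit circle. All fibres are irreducible, and the singular ones are cuspidal. Let $F$ be the fibre class and $S$ the class of the section at infinity. By Nakai's criterion, $S+kF$ is ample for $k\ge3$.

On an annulus $A$ around the unit circle, $f$ has a holomorphic sixth root. Hence $\pi^{-1}(A)=E\times A$ for a fixed elliptic curve $E$, and the section is $\{0\}\times A$. Let $(\theta,\tau)$ be oriented linear coordinates on $E=\R^2/\Z^2$.

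\begin{lemma}\label{model}
For some even $k\ge4$, the class $a=S+kF$ contains a symplectic form $\omega^0$ taming $I$, with the following properties. It is $I$-K\"ahler over the complement of a compact subset of $A$. Over a smaller annulus $A_0\subset A$, with coordinates $(x,p)\in\R/\Z\times(-7,7)$, it equals $d\theta\wedge d\tau+dx\wedge dp$.
\end{lemma}
\begin{proof}
We use Thurston's argument. Let $\kappa$ be a K\"ahler form in the class $S+3F$. On $E\times A$ we can write $\kappa=d\theta\wedge d\tau+d\alpha$. Let $\chi$ be a cut-off function on $A$, equal to $1$ near the unit circle, and let $\sigma$ be an area form on $\C P^1$ of total area $1$. The form $\kappa-d(\chi\alpha)$ is positive on the fibres over $A$. Hence $\omega^0=\kappa-d(\chi\alpha)+(k-3)\pi^*\sigma$ tames $I$ for large $k$. For large $k$, the region where $\chi=1$ also contains an annulus $A_0$ of the required area, parallel to the unit circle.
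\end{proof}

Let $P$ be the class of the torus $S^1_\theta\times S^1_x\subset E\times A_0$, and put
\[
R=F+P .
\]
We have $P^2=P\cdot F=P\cdot a=0$, hence $P\cdot S=0$ and $a\cdot R=1$.

\begin{lemma}\label{root}
The classes $F$ and $P$ are linearly independent. There is a root $\delta$ with $\delta\cdot a=0$, $\delta\cdot F=-1$ and $\delta\cdot R=1$.
\end{lemma}
\begin{proof}
The circle $S^1_\tau$ bounds on both sides of the hypersurface $\{p=0\}$, because it can be moved into a cuspidal fibre, which is simply connected. This gives an integral class $Q$ with $Q\cdot P=1$, and proves the first assertion. Since $F$ and $S$ span a unimodular lattice, we may assume that $Q$ is orthogonal to both. Then
\[
\delta=-S+(k-2)F+2Q+\Big(\frac{k-2}{2}-Q^2\Big)P
\]
satisfies $\delta^2=-2$, $\delta\cdot F=-1$, $\delta\cdot S=k$ and $\delta\cdot P=2$.
\end{proof}

We now define a Hamiltonian flow on $A_0$. Choose smooth functions $h(p)$ and $\phi(x)$ as follows.
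\begin{itemize}
\item The function $h$ is odd, supported in $[-2,2]$, non-negative on $[0,2]$, and equal to $\frac32$ near $p=1$. It takes the value $1$ at exactly two points $p_1\in(0,1)$ and $p_2\in(1,2)$, and $h'(p_i)\ne0$.
\item The function $\phi$ satisfies $\phi(x+\frac12)=-\phi(x)$ and $0<\phi\le2$ on $(0,\frac12)$. It equals $2$ near $x=\frac14$, and $\phi'(0)\ne0$.
\end{itemize}
Let $H_1(p)$ be the compactly supported primitive of $h$. Let $H_2=B(p)G(x)$, where $G'=-\phi$ and $|G|\le\frac12$, and where $B$ is a cut-off function supported in $(-6,6)$, equal to $1$ on $[-4,4]$, with $|B'|\le1$. Take non-negative functions $\lambda_1(\tau)$ and $\lambda_2(\tau)$ of integral $1$, supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. Put
\[
H=\lambda_1H_1+\lambda_2H_2,\qquad X_H=\partial_pH\,\partial_x-\partial_xH\,\partial_p,\qquad\omega=\omega^0+d(H\,d\tau).
\]
The forms $\omega^0+\lambda\,d(H\,d\tau)$ all have the same square. So $\omega$ is joined in $\cS_a$ to $\omega^0$, and then linearly to any $I$-K\"ahler form in the class $a$.

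On $E\times A_0$ we have $\omega=d\theta\wedge d\tau+\omega_H$, where $\omega_H=dx\wedge dp+dH\wedge d\tau$ is exact. The kernel of $\omega_H$ is the integrable distribution
\[
\mathcal D=\langle\partial_\theta,\ \partial_\tau+X_H\rangle ,
\]
which is the $\omega$-orthogonal complement of $TA_0$. The compact leaves of $\mathcal D$ are the tori $S^1_\theta\times\gamma$, where $\gamma$ is a closed orbit of $\partial_\tau+X_H$ in $S^1_\tau\times A_0$. If $\gamma$ has period $m$ and winds $m'$ times in the $x$-direction, then the leaf has class $mF+m'P$.

For $|p|<2$, the lift of the time-one map is
\begin{equation}\label{map}
(x,p)\longmapsto\big(x+h(p),\ p+\phi(x+h(p))\big).
\end{equation}
It exchanges the points $(\frac34,-1)$ and $(-\frac34,1)$. Let $\gamma$ be the corresponding closed orbit of period two, and define
\[
V=S^1_\theta\times\gamma .
\]
This is a connected embedded $\omega$-symplectic torus in the class $2F$. Near $\gamma$ the flow acts by translations. So $V$ has a neighbourhood $V\times D^2$ on which $\omega$ is a product and the tori $V\times\{\mathrm{pt}\}$ are leaves of $\mathcal D$.

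Define an $\omega$-compatible almost-complex structure $J_0$ as follows. On $E\times A_0$ it preserves the splitting $\mathcal D\oplus TA_0$, and it is given by the complex structures of $E$ on $\mathcal D\cong TE$ and of $A_0$ on $TA_0$. Near the singular fibres it equals $I$. Elsewhere we take any compatible extension preserving the tangent spaces of the fibres of $\pi$. Then $V$ is $J_0$-holomorphic, and so are all the fibres over $\C P^1\setminus\{|p|<6\}$.

\begin{lemma}\label{four}
There are exactly four irreducible $J_0$-holomorphic curves in the class $R$. They are regular embedded tori, disjoint from $V$. Some class $e\in H_2(X\setminus V,\Z)$ contains an odd number of them.
\end{lemma}
\begin{proof}
Let $C$ be such a curve. Since $R\cdot F=0$ and $R\ne F$, positivity of intersections shows that $C$ misses the $J_0$-holomorphic fibres. Hence $C\subset E\times A_0$. The exact form $\omega_H$ is non-negative on complex lines and vanishes only on $\mathcal D$. So $C$ is a compact leaf of $\mathcal D$, with $m=m'=1$.

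An orbit starting at $|p|\ge2$ moves by at most $\frac12$ in the $x$-direction in unit time. By \eqref{map}, the orbits with $m=m'=1$ are therefore those through the four points $(0,p_i)$ and $(\frac12,p_i)$, $i=1,2$. At these points the linearized return map $T$ satisfies $\det(T-1)=-h'\phi'\ne0$.

The linearized flow defines a flat symplectic connection $\nabla$ on the normal bundle $TA_0|_C$, and the normal Cauchy--Riemann operator of $C$ is $\nabla^{0,1}$. If $\nabla^{0,1}\xi=0$, then the exact form $d\big(\omega(\xi,\nabla\xi)\big)$ on $C$ is non-negative and vanishes only where $\nabla\xi=0$. Thus $\xi$ is parallel, and so it is zero. The operator has index zero, hence it is surjective, and $C$ is regular.

Let $\Lambda(\tau)=\int_0^\tau\lambda_1$. The two orbits at level $p_i$ bound the annulus
\[
W_i=\{(\tau,x,p_i):0\le x-\Lambda(\tau)\le\tfrac12\}.
\]
The orbit $\gamma$ stays in $\{|p|\le1\}$, so it misses $W_2$. The two tori at level $p_2$ are therefore homologous in $X\setminus V$. On the other hand, $\gamma$ crosses the level $p_1$ twice, at times when $\Lambda=1$: upwards at $x=\frac14$ and downwards at $x=\frac34$. Hence $\gamma\cdot W_1=\pm1$, and $S^1_\theta\times W_1$ represents the non-zero class $\pm[S^1_\theta]$ in $H_3(X,X\setminus V)\cong H_1(V)$. Since $H_3(X)=0$, the boundary map to $H_2(X\setminus V)$ is injective. So the two tori at level $p_1$ are not homologous in $X\setminus V$, and the class of either one can serve as $e$.
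\end{proof}

\section{Main Theorems}

We keep the notation of the previous section, and $\delta$ is the root of Lemma \ref{root}. By Moser's lemma, a diffeomorphism isotopic to the identity carries $\omega$ to an integral K\"ahler form on $(X,I)$. It is therefore enough to prove the theorems for $\omega$. We first show that a torus in the class $R$ follows $V$ around any loop.

\begin{lemma}\label{follow}
Let $(\omega_t,V_t)$, $t\in S^1$, be a smooth loop based at $(\omega,V)$, where $\omega_t\in\cS_a$ and $V_t$ is an embedded $\omega_t$-symplectic torus. Then there are a smooth map $\zeta:S^1\to S^1$ of non-zero degree and a smooth loop of embedded $\omega_{\zeta(t)}$-symplectic tori $R_t$ in the class $R$, with $R_t$ disjoint from $V_{\zeta(t)}$.
\end{lemma}
\begin{proof}
The compatible almost-complex structures which make a given symplectic surface holomorphic form a contractible space. So we can choose a loop $J_t$ of $\omega_t$-compatible structures, based at $J_0$, for which $V_t$ is $J_t$-holomorphic. We use the standard compactness, transversality and intersection theory of pseudoholomorphic curves \cite{wen}.

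Since $a$ is integral and $a\cdot R=1$, a stable $J_t$-holomorphic map in the class $R$ has exactly one non-constant component, and this component is simple. By the adjunction formula, it is either an embedded torus or a non-embedded sphere. It is disjoint from $V_t$, because $R\cdot[V]=0$ and $R\ne[V]$.

For $t$ near $0$, Lemma \ref{four} and compactness show that there are only four such curves, all regular tori. Perturb $J_t$ generically, away from $V_t$ and from $t=0$. Spheres in the class $R$ have expected dimension $-2$, so they do not occur in the family. Therefore
\[
\cM=\{(t,C):\ C\text{ is an embedded $J_t$-holomorphic torus in the class }R\}
\]
is a compact $1$-manifold without boundary, and $0$ is a regular value of the projection $\cM\to S^1$.

Suppose that every component of $\cM$ has degree zero over $S^1$. Then the pull-back $\widetilde\cM$ of $\cM$ to $\R$ is a union of circles, each containing an even number of points over $t=0$. Choose an ambient isotopy $\varphi_t$, $t\in\R$, with $\varphi_0=\mathrm{id}$ and $\varphi_t(V)=V_t$. The class $[\varphi_t^{-1}(C)]\in H_2(X\setminus V)$ is constant on each circle. Hence every class in $H_2(X\setminus V)$ contains an even number of the four tori, which contradicts Lemma \ref{four}. So some component has non-zero degree, and a parametrization of it gives $\zeta$ and $R_t$.
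\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Proposition \ref{kahler}, there is a smooth loop $\omega_t$, $t\in\R/\Z$, in $\cS_a$, based at $\omega$, with winding number $\pm1$. Moser's method, applied with periodic primitives, gives an isotopy $f_t$, $t\in\R$, such that
\[
f_0=\mathrm{id},\qquad f_t^*\omega_t=\omega,\qquad f_{t+1}=f_t\circ f_1 .
\]
Then $\psi=f_1$ is a symplectomorphism of $(X,\omega)$ which is smoothly isotopic to the identity. The surfaces $f_t(V)$ are $\omega_t$-symplectic, and $f_n(V)=\psi^n(V)$.

Suppose that two of the tori $\psi^j(V)$, with different exponents, are symplectically isotopic. Then $\psi^n(V)$ is symplectically isotopic to $V$ for some $n>0$. Follow the path $(\omega_t,f_t(V))$, $0\le t\le n$, by this isotopy, keeping the form equal to $\omega$. After reparametrization we obtain a smooth loop of pairs based at $(\omega,V)$, whose loop of forms has winding number $\pm n$.

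By Lemma \ref{follow}, after composing with a map of some degree $m\neq0$, this loop carries two disjoint loops of symplectic tori, in the classes $2F$ and $R$. By Lemma \ref{root},
\[
\delta\cdot2F=-2<0<1=\delta\cdot R .
\]
Proposition \ref{two} then gives $mn=0$, a contradiction. This proves the first assertion.

For the second, fix $n$, and let $\beta$ be a closed form in the class $\delta$. If $\varepsilon>0$ is small, then $f_t(V)$ is $(\omega_t+\varepsilon\beta)$-symplectic for $|t|\le|n|$. By Proposition \ref{kahler}, the loop $\omega_t+\varepsilon\beta$ is contractible in $\cS_{a+\varepsilon\delta}$. Apply Moser's lemma with parameters to a contraction. This deforms the path $(\omega_t+\varepsilon\beta,f_t(V))$, with fixed endpoints, to a path along which the form is constant. Hence $V$ and $\psi^n(V)$ are symplectically isotopic for $\omega+\varepsilon\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
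We claim that every symplectic form $\omega'$ on $X$ which is positive on $V$ satisfies
\begin{equation}\label{cone}
|[\omega']\cdot P|\le[\omega']\cdot F .
\end{equation}

Let $Y$ be the rational elliptic surface $w_2^2=w_1^3+f_0(z)$, where $f_0$ has six simple zeros and degree six. As in Lemma \ref{model}, it has a symplectic form with fibre area $2$ which is a product near a smooth fibre. Let $(M,\omega_M)$ be the symplectic sum \cite{gom} of $(X,\omega)$ and $Y$ along $V$ and this fibre, formed using the product neighbourhoods. Then $b^+(M)>1$. The complement $Y_0$ of a neighbourhood of the fibre is simply connected, so $H_2(\partial Y_0)\to H_2(Y_0)$ is injective. By the Mayer--Vietoris sequence, $H_2(X\setminus V)\to H_2(M)$ is injective. We regard the class $e$ of Lemma \ref{four} as a class in $M$.

Choose an $\omega_M$-compatible structure $J$ which equals $J_0$ outside the product neighbourhood of $V$, and which makes the tori $V\times\{\mathrm{pt}\}$ and the fibres of $Y_0$ holomorphic. The class $e$ has zero intersection with these fibres and with the fibres of $\pi$ over $\C P^1\setminus\{|p|<6\}$. As in Lemma \ref{four}, each component of a $J$-holomorphic cycle in the class $e$ is therefore a fibre or a compact leaf of $\mathcal D$. All these curves have positive integral area, and $e$ has area $1$. So the cycle is one of the four tori of Lemma \ref{four}, with multiplicity one.

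These tori are regular. By compactness, the Gromov invariant of $e$ is thus odd. Taubes' theorem $SW=Gr$ \cite{tau3} implies that $2e-K$ is a Seiberg--Witten basic class of $M$, where $K$ is the canonical class of $\omega_M$.

Now form the symplectic sum using $\omega'$ and a rescaled form on $Y$, with the same gluing map up to isotopy. This gives a symplectic form $\omega'_M$ on $M$, equal to $\omega'$ on the complement of a neighbourhood of $V$ in $X$. Let $K'$ be its canonical class. The canonical class of $X$ is zero and that of $Y$ is minus the fibre. By the formula for the canonical class of a symplectic sum \cite[Lemma 2.4]{ion-par2}, both $K$ and $K'$ equal the class of a push-off of $V$, modulo rim tori. Rim tori are null-homologous in $X$, so they have zero $\omega'_M$-area. Hence
\[
K\cdot[\omega_M']=K'\cdot[\omega_M']=2[\omega']\cdot F,\qquad e\cdot[\omega_M']=[\omega']\cdot(F+P).
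\]
By \cite{tau2}, every basic class $c$ satisfies $|c\cdot[\omega_M']|\le K'\cdot[\omega_M']$. Taking $c=2e-K$ gives \eqref{cone}.

Let $\Omega$ be a non-zero holomorphic $2$-form on $(X,I)$. The classes $F$ and $P$ are independent, orthogonal and of square zero. By the Hodge index theorem, $P$ is not of type $(1,1)$, so we can normalize $\Omega$ by $\int_P\Omega=1$. For a K\"ahler form $\kappa$ in the class $a$, the forms $\kappa+s\operatorname{Re}\Omega$ are symplectic. They have area $1$ on $F$ and area $s$ on $P$. Pulling them back by a Moser diffeomorphism gives a path $\omega_s$ starting at $\omega$, with the same periods.

If an $\omega_s$-symplectic surface were smoothly isotopic to $V$, isotopy extension would give a form in the class $[\omega_s]$ which is symplectic on $V$. It would be positive on $V$, since its integral is $2$. For $s>1$ this contradicts \eqref{cone}.
\end{proof}

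\end{document}
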